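\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Star}{\mathsf{star}}
\newcommand{\Link}{\mathsf{link}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Stronger Lower Bounds and a Square-Root Upper Bound on the Rounds for Parallel Submodular Function Minimization and Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
Chakrabarty, Chen and Khanna proved that minimizing an integer-valued submodular function on $N$ elements with values in $[-N,N]$ takes $\Omega((N/\log Q)^{1/3})$ rounds of $Q$ parallel queries, and that matroid intersection takes as many. They asked whether the bound can be made nearly linear. This is known for functions of exponential range. It has remained open for polynomial range, where no sublinear algorithm was known.

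We strengthen their theorem for submodular functions and show that it cannot be made nearly linear. For values in $[-M,M]$ with $M\ge N$, we prove a lower bound of $\Omega((N\log^2(2M/N)/\log Q)^{1/3})$ rounds, up to a ceiling of $N/\log Q$. This contains both earlier lower bounds and is polynomially larger than either at intermediate ranges. In the other direction, $O(\sqrt N\log^{3/2}N)$ rounds of polynomially many queries suffice for every polynomial range. They also suffice for matroid intersection, where the best previous bound was $O(N^{2/3})$.
\end{abstract}

\section{Introduction}

A function $f$ on the subsets of an $N$-element set $U$ is \emph{submodular} if $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$ for all $S,T$. We say that $f$ has \emph{range $M$} if its values are integers in $[-M,M]$. Submodular function minimization (SFM) asks for a minimizer of $f$, given an oracle for its values. A parallel algorithm submits its queries in rounds, at most $Q$ at a time, and each batch may depend on the answers to earlier batches. We count only rounds and queries.

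SFM can be solved in $O(N\log N)$ rounds with $Q=\poly(N)$~\cite{Jia}. Balkanski and Singer~\cite{BS} showed that $\Omega(\log N/\log\log N)$ rounds are necessary. Chakrabarty, Chen and Khanna~\cite{CCK} raised this to $\Omega((N/\log Q)^{1/3})$, already for range $N$, and asked whether the truth is nearly linear. Chakrabarty, Graur, Jiang and Sidford~\cite{CGJS22} then proved an $\Omega(N/\log N)$ bound using functions of exponential range, and posed the same question for polynomial range. Their later algorithm~\cite{CGJS23} takes $\tilde O(N^{1/3}M^{2/3})$ rounds and $\poly(N,M)$ queries, which is sublinear only when $M\ll N$. Throughout, $\tilde O$ and $\tilde\Omega$ hide factors polylogarithmic in $N$.

Our first result extends the main theorem of~\cite{CCK} to a bound that grows with the range.

\begin{mdframed}
\begin{theorem}\label{thm:lb}
Let $M,Q\ge N$ and $L=\log_2(2M/N)$. A randomized algorithm that makes at most $Q$ queries per round and solves SFM for range $M$ with probability at least $2/3$ needs
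\[
\Omega\left(\min\left\{\Big(\frac{NL^2}{\log Q}\Big)^{1/3},\ \frac{N}{\log Q}\right\}\right)
\]
rounds. The same holds if it only has to report the minimum value.
\end{theorem}
\end{mdframed}

Taking $M=N$ gives the bound of~\cite{CCK}. Taking $M=2^{N/\log N}$ gives the bound of~\cite{CGJS22}, with a smaller range than theirs. Our second result answers the question of~\cite{CCK,CGJS22} for polynomial range: there is no nearly linear lower bound.

\begin{mdframed}
\begin{theorem}\label{thm:ub}
A randomized algorithm solves SFM for range $M$, with probability at least $1-1/N$, in $O(\sqrt N\log^{3/2}(NM))$ rounds of $\poly(N,M)$ queries.
\end{theorem}
\end{mdframed}

In \emph{matroid intersection} we have rank oracles for two matroids on $U$ and seek a largest set that is independent in both. The lower bound of~\cite{CCK} holds here too. Blikstad~\cite{Bli} gave an $O(N^{3/4})$-round algorithm, and Blikstad and Tu~\cite{BT} improved it to $O(N^{2/3})$ rounds.

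\begin{mdframed}
\begin{theorem}\label{thm:mi}
A randomized algorithm solves matroid intersection, with probability at least $1-1/N$, in $O(\sqrt N\log^{3/2}N)$ rounds of $\poly(N)$ rank queries. Given integer weights in $[-W,W]$, it finds a common independent set of maximum weight in $O(\sqrt N\log^{3/2}(NW))$ rounds of $\poly(N,W)$ rank queries.
\end{theorem}
\end{mdframed}

The following table compares the bounds for $Q=\poly(N)$. Constant factors are omitted, and $C>1$ and $0<\gamma<1$ are constants. The earlier bound $N^\gamma$ comes from keeping $\log M/\log N$ layers of the construction in~\cite{CGJS22}.

\begin{center}
\begin{tabular}{l|cc|cc}
&\multicolumn{2}{c|}{Lower bound}&\multicolumn{2}{c}{Upper bound}\\
&before&here&before&here\\\hline
Matroid intersection&$(N/\log N)^{1/3}$&unchanged&$N^{2/3}$&$\tilde O(\sqrt N)$\\
SFM, $M=N$&$(N/\log N)^{1/3}$&unchanged&$\tilde O(N)$&$\tilde O(\sqrt N)$\\
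SFM, $M=N^C$&$(N/\log N)^{1/3}$&$(N\log N)^{1/3}$&$\tilde O(N)$&$\tilde O(\sqrt N)$\\
SFM, $M=2^{N^\gamma}$&$\tilde\Omega(N^{\max\{1/3,\gamma\}})$&$\tilde\Omega(N^{(1+2\gamma)/3})$&$\tilde O(N)$&unchanged
\end{tabular}
\end{center}

We do not determine the exact exponent for polynomial range or for matroid intersection. It now lies between $1/3$ and $1/2$. We do obtain a tight bound for the approximate problem that the instances of~\cite{CCK} make hard. Those instances have marginals $f(S+e)-f(S)$ in $[-1,1]$ and remain hard up to additive error about $N^{2/3}$.

\begin{mdframed}
\begin{theorem}\label{thm:apx}
For submodular functions with marginals in $[-1,1]$ and any $\Delta\in[1,N]$, a set of value at most $\min f+\Delta$ can be found with probability $2/3$ in $O(N/\Delta)$ rounds of $\poly(N)$ queries. If $Q\ge N$ and $(N^2\ln Q)^{1/3}\le\Delta\le N/48$, then $\Omega(N/\Delta)$ rounds are necessary.
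\end{theorem}
\end{mdframed}

\subsection{Related Work}

Our lower bound keeps the plan of~\cite{BS,CCK}, in which each round uncovers one layer of a hidden structure. It takes the idea of decaying scales from~\cite{CGJS22}. The functions themselves are different: they are sums of one-sided versions of a gadget that Svitkina and Fleischer~\cite{SF} used for hardness of approximation.

The parallel complexity of nonsmooth convex optimization goes back to Nemirovski~\cite{Nem}. Random smoothing combined with acceleration is due to Duchi, Bartlett and Wainwright~\cite{DBW}, and Theorem~\ref{thm:apx} sharpens their method for submodular functions. Bubeck et al.~\cite{BJLLS} and Carmon et al.~\cite{ReSQue} showed that one batch of Gaussian samples, suitably reweighted, describes the smoothed function in a whole ball. This is our basic step. Those algorithms, and~\cite{CGJS23}, use a Gaussian of fixed shape, and their round counts are polynomial in the inverse accuracy.

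We instead choose the shape by minimizing the objective of Gaussian variational inference, whose convexity and optimality conditions are well known~\cite{OA,CB}. We follow its minimizer as in short-step interior point methods~\cite{Ren} and simulated annealing~\cite{KV}. The optimized covariance plays a role like that of the weights of Lee and Sidford~\cite{LS}. The new ingredient is a curvature bound, Lemma~\ref{lem:curv}, which lets each step be taken in one round.

For sequential SFM, the recent algorithm of Ene and Nguyen~\cite{EN} makes $O(N^2\log N)$ queries in strongly polynomial time.

\section{Technical Overview}

This section is informal, and the proofs do not depend on it.

\paragraph{A chain of keys.}
Divide the universe into public layers of size $n$, and hide a random half of each layer, its \emph{key}. Consecutive layers are joined by a term that looks symmetric unless the query is correlated with their keys. Knowing one key therefore reveals the next, and no more.

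To stay hidden from $Q$ queries, each term must charge a toll of about $\sqrt{n\log Q}$ to a set that follows the keys. A set can abandon the keys at a one-time cost of $n/2$. So the minimizer follows them for only $p\approx\sqrt{n/\log Q}$ layers, which gives the exponent $1/3$.

Now halve the weight of the terms after every $p$ layers. The remaining tolls form a geometric series, so abandoning the keys never pays. With $L$ halvings we have $pL$ layers and $N\approx p^3L\log Q$ elements. This is Theorem~\ref{thm:lb}.

\paragraph{A path of Gaussians.}
For the algorithm, let $F$ be the Lov\'asz extension of $f$, penalized outside the unit cube. After evaluating $F$ at polynomially many samples from a Gaussian, we can estimate its mean under every statistically close Gaussian. So in one round we can optimize over a ball of Gaussians of constant radius.

We track the Gaussian that minimizes $\beta\,\E F$ plus its relative entropy from the standard Gaussian, as $\beta$ grows. As for any central path, doubling $\beta$ moves the minimizer a distance $O(\sqrt N)$, measured by the Hessian of the objective.

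\paragraph{Where the structure is used.}
The difficulty is that a move may be short in the Hessian norm and statistically long. Near the apex of a round cone, for example, a shift along the axis can be offset by a slight dilation of the covariance.

The Lov\'asz extension, however, bends only on the hyperplanes $x_i=x_j$. A typical Gaussian sample is unexceptional in all of these $O(N^2)$ normal directions at once. A small change of covariance therefore cannot offset a large shift of the mean, and the statistical norm is at most $O(\sqrt{\log(NM)})$ times the Hessian norm. The argument needs only that there are few hyperplanes, so we prove it in that generality.

\section{The Lower Bound Functions}

Fix positive integers $p,k,\lambda$, and put $n=4p\lambda$ and $r=pk$. Assume $(r+1)n\le N$. Choose disjoint layers $W_0,\dots,W_r\subseteq U$ of size $n$. All other elements are ignored by the functions.

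Split each layer into $n/2$ pairs. The key $H_t\subseteq W_t$ contains one element of each pair, chosen uniformly and independently. Let $H=\bigcup_tH_t$. Put $V_0=W_0$ and $V_t=W_{t-1}\cup W_t$ for $t\ge1$, and write $d_t(S,P)=|(S\triangle P)\cap V_t|$. For $1\le t\le r$ define
\[
\Star_t(S)=\min\{d_t(S,\emptyset),\,d_t(S,U)\},\qquad
\Link_t(S)=\min\{\Star_t(S),\ \lambda+d_t(S,H)\}.
\]
The weights are $w_t=2^{k-\lceil t/p\rceil}$ for $t\ge1$, and $w_0=w_1$. For $0\le i\le r$ let
\[
f_i(S)=w_0\,d_0(S,H)+\sum_{t=1}^{i}w_t\,\Link_t(S)+\sum_{t=i+1}^{r}w_t\,\Star_t(S).
\]
The function $f_i$ depends only on the keys $H_0,\dots,H_i$. Each of its $r+1$ terms is an integer between $0$ and $2^{k-1}n$, so it has range $2^{k-1}N$. The hard pair is $f_r$ and $f_{r-1}$.

\subsection{Submodularity}

\begin{lemma}
Every $f_i$ is submodular.
\end{lemma}
\begin{proof}
The term $d_0(\cdot,H)$ is modular. For $t\ge1$ and bits $a\ge b$, set
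\[
c(S,a,b)=\sum_{e\in V_t\cap H}|\mathbf 1_S(e)-a|+\sum_{e\in V_t\setminus H}|\mathbf 1_S(e)-b|+\lambda(a-b).
\]
Each summand is submodular in $(\mathbf 1_S,a,b)$. Minimizing over the three admissible pairs $(a,b)$ gives $\Link_t(S)$. If $(a,b)$ and $(a',b')$ are optimal for $S$ and $S'$, their coordinatewise maximum and minimum are admissible. Hence
\begin{align*}
\Link_t(S)+\Link_t(S')&\ge c(S\cup S',a\vee a',b\vee b')+c(S\cap S',a\wedge a',b\wedge b')\\
&\ge\Link_t(S\cup S')+\Link_t(S\cap S').
\end{align*}
Restricting to $a=b$ proves the same for $\Star_t$.
\end{proof}

\subsection{Minimizers}

\begin{lemma}\label{lem:gap}
$\min f_{r-1}\ge\min f_r+n/4$.
\end{lemma}
\begin{proof}
Let $\mu=\lambda\sum_{t=1}^rw_t$, so that $f_r(H)\le\mu$. Fix any $S$. In $f_{r-1}(S)$, term $t$ attains its value at some pattern $P_t\in\{\emptyset,U,H\}$, with $P_0=H$ and $P_r\ne H$. Let $j$ be the first index with $P_j\ne H$.

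Terms $1,\dots,j-1$ pay the tolls $\lambda w_t$. Terms $j-1$ and $j$ both involve $W_{j-1}$, where their patterns differ in $n/2$ elements. Since $w_{j-1}\ge w_j$, the triangle inequality gives
\[
f_{r-1}(S)\ge\lambda\sum_{t=1}^{j-1}w_t+w_j\,n/2 .
\]
Each of the values $w_j,w_j/2,\dots,1$ occurs at most $p$ times among $w_j,\dots,w_r$. Therefore $\lambda\sum_{t\ge j}w_t\le\lambda p(2w_j-1)=w_jn/2-n/4$, and $f_{r-1}(S)\ge\mu+n/4$.
\end{proof}

\subsection{Indistinguishability}

\begin{lemma}\label{lem:hide}
Let $Q\ge N\ge10$ and $\lambda\ge32p\ln Q$. Draw $H$ at random and let the input be $f_r$ or $f_{r-1}$ with equal probability. An algorithm with at most $r$ rounds of $Q$ queries identifies which it is with probability at most $0.55$.
\end{lemma}
\begin{proof}
First fix $S$ and $t\ge1$. We have $\Star_t(S)\le n$. A pair in $V_t$ contributes $1$ to $d_t(S,H)$ if $S$ contains both or neither of its elements. Otherwise it contributes $0$ or $2$ with equal probability. So $d_t(S,H)-n$ is a sum of at most $n$ independent random signs, and Hoeffding's inequality gives
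\begin{equation}\label{eq:hoef}
\Pr[\Link_t(S)\ne\Star_t(S)]\le e^{-\lambda^2/(2n)}=e^{-\lambda/(8p)}\le Q^{-4}.
\end{equation}

Fix the algorithm's coins, and simulate it by answering round $i$ according to $f_{i-1}$. The queries of round $i$ are then determined by $H_0,\dots,H_{i-2}$. For $t\ge i$, the function $\Link_t$ depends only on $H_{t-1}$ and $H_t$, which are independent of those queries.

By~\eqref{eq:hoef} and a union bound, with probability at least $1-r^2Q^{-3}\ge0.9$ the following holds for all $i\le r$: every query $S$ of round $i$ has $\Link_t(S)=\Star_t(S)$ for all $t\ge i$. In that case $f_{i-1}$, $f_{r-1}$ and $f_r$ agree on these queries. By induction on $i$, the runs on $f_r$ and on $f_{r-1}$ both coincide with the simulation, so they give the same output.
\end{proof}

\section{The Lower Bound: Proof of Theorem~\ref{thm:lb}}

Let $b=\lceil\ln Q\rceil$. If $N<256b$, the claimed bound is a constant and there is nothing to prove. Otherwise set
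\[
k=\min\Big\{\lfloor L\rfloor,\ \Big\lfloor\frac N{256b}\Big\rfloor\Big\},\qquad
p=\Big\lfloor\Big(\frac N{256kb}\Big)^{1/3}\Big\rfloor,\qquad\lambda=32pb .
\]
These are positive integers. We have $(r+1)n\le2pk\cdot128p^2b\le N$, and the range is at most $2^{k-1}N\le M$.

Both $\min f_r\le\mu$ and $\min f_{r-1}>\mu$ hold for every $H$, with $\mu$ as in the proof of Lemma~\ref{lem:gap}. So the minimum value identifies the input. An algorithm that outputs a minimizer learns this value with one more query. By Lemma~\ref{lem:hide}, either kind of algorithm needs at least
\[
r=pk\ge\tfrac12\big(Nk^2/(256b)\big)^{1/3}
\]
rounds. The two possible values of $k$ give the two terms in the theorem.\qed

\section{Following a Path of Gaussians}

Theorems~\ref{thm:ub} and~\ref{thm:mi} follow from a statement about convex functions. Norms of vectors are Euclidean. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm.

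\begin{mdframed}
\begin{theorem}\label{thm:engine}
Let $d\ge2$, $m,K\ge1$ and $0<\eps\le1/2$. Let $F:\R^d\to\R$ be convex and $K$-Lipschitz, with a minimizer $x^*$ of norm at most $\sqrt d$. Suppose that $F$ is affine on each cell of some arrangement of at most $m$ hyperplanes. Put $\Lambda=\ln(30dmK/\eps)$.

Given $d,m,K,\eps$ and an oracle for the values of $F$, a randomized algorithm finds $x$ with $F(x)\le F(x^*)+\eps$, with probability at least $1-\eps$. It uses $O(\sqrt d\,\Lambda^{3/2})$ rounds of $\poly(d,K,1/\eps,\Lambda)$ queries.
\end{theorem}
\end{mdframed}

The algorithm does not need to know the hyperplanes. In this section ``$\poly$'' means a fixed polynomial in $d,K,1/\eps,\Lambda$. The vector $g$ is a standard Gaussian in $\R^d$, with density $\phi$. All Gaussians are nondegenerate.

\subsection{Local Coordinates}

Let $\gamma=\cN(x,AA^\top)$. For $z=(u,B)$, with $u\in\R^d$ and $B\succ-I$ symmetric, let $\gamma[z]$ be the law of
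\[
x+A\big(u+(I+B)g\big).
\]
Put $\|z\|^2=\|u\|^2+\|B\|_F^2$. Every Gaussian $\gamma'$ equals $\gamma[z]$ for exactly one $z$, and we define $D(\gamma,\gamma')=\|z\|$. Replacing $A$ by $AO$ with $O$ orthogonal replaces $z$ by $(O^\top u,O^\top BO)$. So $D$ does not depend on the choice of $A$.

\begin{lemma}\label{lem:tri}
$1+D(\gamma,\gamma'')\le(1+D(\gamma,\gamma'))(1+D(\gamma',\gamma''))$. If $D(\gamma,\gamma')<1$, then also $1+D(\gamma',\gamma)\le(1-D(\gamma,\gamma'))^{-1}$.
\end{lemma}
\begin{proof}
Let $\gamma'=\gamma[(u,B)]$. Use $A(I+B)$ as the square root of its covariance, and let $\gamma''=\gamma'[(u',B')]$. Put $C=(I+B)(I+B')$. The coordinates of $\gamma''$ at $\gamma$ are $u''=u+(I+B)u'$ and $B''=(CC^\top)^{1/2}-I$.

The trace of $C$ is at most the sum of its singular values, so $\|B''\|_F\le\|C-I\|_F$. The first claim now follows from
\[
(u'',\,C-I)=(u,B)+(I+B)(u',B').
\]
For the second, the coordinates of $\gamma$ at $\gamma'$ are $-(I+B)^{-1}(u,B)$.
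\end{proof}

Let $R_z$ be the density of $u+(I+B)g$ divided by $\phi$. The next lemma says that reweighting by $R_z$ is harmless in a ball of constant radius.

\begin{lemma}\label{lem:ratio}
There is an absolute constant $\rho\in(0,1/10]$ such that, for $\|z\|\le\rho$, every unit direction $h$ and $j\in\{1,2,3\}$,
\[
\big(\E\,|\partial_h^jR_z(g)|^4\big)^{1/4}=O(d^3).
\]
Here the derivatives are taken in $z$.
\end{lemma}
\begin{proof}
We have
\[
\ln R_z(y)=\tfrac12\|y\|^2-\tfrac12\|(I+B)^{-1}(y-u)\|^2-\ln\det(I+B).
\]
For $\|z\|\le1/10$, its first three derivatives along $h$ are $O(d+\|y\|^2)$. Hence $|\partial_h^jR_z(y)|=O((d+\|y\|^2)^3)\,R_z(y)$. By Cauchy--Schwarz it suffices to show that $\E R_z(g)^8=O(1)$.

In an eigenbasis of $B$, this expectation is a product $\prod_i\psi(u_i,b_i)$, where $b_i$ are the eigenvalues and $\psi$ is the same expectation in dimension one. The function $\psi$ is finite and smooth near the origin. It equals $1$ there, and it is at least $1$ by Jensen's inequality. So its gradient vanishes at the origin, and $\psi(s,t)\le e^{O(s^2+t^2)}$ nearby. The product is at most $e^{O(\|z\|^2)}$.
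\end{proof}

\subsection{The Path}

Let $\bar\beta=3d/\eps$. For $0<\beta\le\bar\beta$ define
\[
V_\beta(y)=\beta F(y)+\tfrac12\|y\|^2,\qquad
G_\beta(\gamma)=\E_{X\sim\gamma}V_\beta(X)-\tfrac12\ln\det\operatorname{Cov}(\gamma).
\]
In the coordinates at any $\gamma=\cN(x,AA^\top)$ we have, up to an additive constant, $G_\beta(\gamma[z])=\beta\Phi(z)+\Psi(z)$, where
\begin{align*}
\Phi(z)&=\E F\big(x+A(u+(I+B)g)\big),\\
\Psi(z)&=\tfrac12\|x+Au\|^2+\tfrac12\|A(I+B)\|_F^2-\ln\det(I+B).
\end{align*}
The function $\Phi$ is convex and bounded below. It is smooth, being the integral of $F$ against a Gaussian density. The function $\Psi$ is smooth and strongly convex, and it tends to infinity at the boundary of its domain. So $G_\beta$ has a unique minimizer $\gamma_\beta$. By the implicit function theorem, $\gamma_\beta$ is differentiable in $\beta$.

For the next two lemmas, fix $\beta$ and use coordinates at $\gamma_\beta=\cN(x,AA^\top)$. Write $v(y)=V_\beta(x+Ay)$ and $\Gamma(z)=G_\beta(\gamma_\beta[z])$. The condition $\nabla\Gamma(0)=0$ says that
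\begin{equation}\label{eq:stat}
\E\nabla v(g)=0,\qquad\E\ip{\nabla v(g)}{Bg}=\tr B\quad\text{for all symmetric }B.
\end{equation}

The map $y\mapsto\beta F(x+Ay)$ is affine on the cells of distinct hyperplanes $\Pi_j$, at most $m$ in number. Let $a_j$ be their unit normals and $s_j$ their surface measures. Across a facet in $\Pi_j$, the gradient jumps by a multiple $\chi_j$ of $a_j$. Convexity gives $\chi_j\ge0$, and the Lipschitz bound gives $\chi_j\le2\beta K\|A\|$. Thus, as a distribution,
\begin{equation}\label{eq:dist}
\nabla^2v=A^\top A\,dy+\sum_ja_ja_j^\top\,\chi_j\,ds_j .
\end{equation}
Let $\nu_j$ be the measure $\phi\,\chi_j\,ds_j$, with total mass $|\nu_j|$. Gaussian integration by parts turns the second part of~\eqref{eq:stat} into $\int\phi\,\nabla^2v=I$, that is,
\begin{equation}\label{eq:iso}
A^\top A+\sum_j|\nu_j|\,a_ja_j^\top=I .
\end{equation}
In particular $\|A\|\le1$, and so $\chi_j\le2\beta K$.

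\begin{lemma}\label{lem:opt}
The mean $x$ of $\gamma_\beta$ satisfies $\|x\|^2\le3d$ and $F(x)\le F(x^*)+3d/(2\beta)$.
\end{lemma}
\begin{proof}
Let $X=x+Ag$. By~\eqref{eq:stat}, $\E\nabla V_\beta(X)=0$ and $\E\ip{\nabla V_\beta(X)}{X-x}=d$. Taking expectations in $V_\beta(x^*)\ge V_\beta(X)+\ip{\nabla V_\beta(X)}{x^*-X}$ gives $\E V_\beta(X)\le V_\beta(x^*)+d$. By Jensen's inequality,
\[
\beta\,(F(x)-F(x^*))+\tfrac12\|x\|^2\le\tfrac12\|x^*\|^2+d\le\tfrac32d .
\]
Both terms on the left are nonnegative.
\end{proof}

\subsection{Curvature}

Let $\kappa=16\Lambda+3$, and write $\Gamma''[z]$ for the second derivative of $\Gamma$ at $0$ in direction $z$. The following lemma is the one place where the number of hyperplanes matters.

\begin{mdframed}
\begin{lemma}\label{lem:curv}
For every $z=(u,B)$ with $B$ symmetric,
\[
\Gamma''[z]\ge\|Au\|^2+\|B\|_F^2\qquad\text{and}\qquad\Gamma''[z]\ge\|z\|^2/\kappa .
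\]
\end{lemma}
\end{mdframed}
\begin{proof}
Put $w(y)=u+By$. For a smooth test function $\zeta$, the second derivative of $t\mapsto\E\zeta(g+tw(g))$ at $0$ is $\int w^\top(\nabla^2\zeta)w\,\phi$. Equivalently, the second derivative of the density of $g+tw(g)$ is $\sum_{i,l}\partial_i\partial_l(w_iw_l\phi)$. This is a Schwartz function, so the formula also holds for $\zeta=v$ with the Hessian~\eqref{eq:dist}. Adding the contribution of $-\ln\det(I+B)$ gives
\begin{equation}\label{eq:hess}
\Gamma''[z]=\|Au\|^2+\|AB\|_F^2+\|B\|_F^2+E,\qquad E=\sum_j\int\ip{a_j}{u+By}^2\,d\nu_j(y).
\end{equation}
This proves the first inequality.

For the second, we claim that for every $j$ and every unit vector $e$,
\begin{equation}\label{eq:tail}
\int\ip ey^2\,d\nu_j(y)\le8\Lambda\,|\nu_j|+1/m .
\end{equation}
The region where $\ip ey^2\le8\Lambda$ contributes at most the first term. For the rest, write $\Pi_j=\{y:\ip{a_j}y=c\}$. Choose a unit vector $a'\perp a_j$ such that $e$ lies in the span of $a_j$ and $a'$. On $\Pi_j$ we have $\ip ey^2\le q$, where $q=c^2+\xi^2$ and $\xi=\ip{a'}y$.

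Under $\phi\,ds_j$, the coordinate $\xi$ has density $e^{-q/2}/(2\pi)$. When $q>8\Lambda$, the bound $q\le8e^{q/8}$ gives $qe^{-q/2}\le8e^{-\Lambda}e^{-\xi^2/4}$. So the remaining region contributes at most
\[
2\beta K\cdot\frac{8e^{-\Lambda}}{2\pi}\int_\R e^{-\xi^2/4}\,d\xi\ \le\ 10\bar\beta Ke^{-\Lambda}=\frac1m .
\]
This proves~\eqref{eq:tail}.

Apply~\eqref{eq:tail} in the direction of $Ba_j$ and sum over $j$. Since $\sum_j|\nu_j|a_ja_j^\top\preceq I$ by~\eqref{eq:iso},
\[
\sum_j\int\ip{a_j}{By}^2\,d\nu_j\le\sum_j\Big(8\Lambda|\nu_j|+\frac1m\Big)\|Ba_j\|^2\le(8\Lambda+1)\|B\|_F^2 .
\]
Now use~\eqref{eq:iso} again, with $\ip{a_j}u^2\le2\ip{a_j}{u+By}^2+2\ip{a_j}{By}^2$:
\[
\|u\|^2=\|Au\|^2+\sum_j|\nu_j|\ip{a_j}u^2\le\|Au\|^2+2E+(16\Lambda+2)\|B\|_F^2 .
\]
Adding $\|B\|_F^2$ and comparing with~\eqref{eq:hess} gives $\|z\|^2\le\kappa\,\Gamma''[z]$.
\end{proof}

The curvature bound has two consequences. The path is short, and approximate minimizers lie close to it.

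\begin{lemma}\label{lem:speed}
Let $\sigma=2\sqrt{\kappa d}$. For $0<\beta\le\beta'\le\bar\beta$ we have $1+D(\gamma_\beta,\gamma_{\beta'})\le(\beta'/\beta)^\sigma$. Also $D(\cN(0,I),\gamma_\beta)\le2\beta K$.
\end{lemma}
\begin{proof}
Let $z(t)$ be the coordinates of $\gamma_t$ at $\gamma_\beta$, and let $h=\beta z'(\beta)=(u,B)$. Differentiating $t\nabla\Phi(z(t))+\nabla\Psi(z(t))=0$ at $t=\beta$ gives
\[
\nabla^2\Gamma(0)\,h=-\beta\nabla\Phi(0)=\nabla\Psi(0).
\]
Take the inner product with $h$. Using $0\preceq I-A^\top A\preceq I$ and Lemmas~\ref{lem:opt} and~\ref{lem:curv},
\[
\Gamma''[h]=\ip x{Au}-\tr\big((I-A^\top A)B\big)\le\sqrt{3d}\,\|Au\|+\sqrt d\,\|B\|_F\le\sqrt{4d\,\Gamma''[h]} .
\]
Hence $\Gamma''[h]\le4d$, and $\|h\|\le\sigma$ by Lemma~\ref{lem:curv}.

This holds at every point of the path, so $D(\gamma_t,\gamma_{t+s})\le s\sigma/t+o(s)$ as $s\downarrow0$. By Lemma~\ref{lem:tri}, the continuous function $t\mapsto\ln(1+D(\gamma_\beta,\gamma_t))$ has upper right derivative at most $\sigma/t$. Integrating proves the first claim.

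For the second, use coordinates at $\cN(0,I)$. There
\[
\Psi(z)-\Psi(0)=\tfrac12\|z\|^2+\tr B-\ln\det(I+B)\ge\tfrac12\|z\|^2,
\]
while $|\Phi(z)-\Phi(0)|\le K\,\E\|u+Bg\|\le K\|z\|$. So the minimizer satisfies $\frac12\|z\|^2\le\beta K\|z\|$.
\end{proof}

\begin{lemma}\label{lem:growth}
There is $\theta=1/\poly$, with $\theta\le\min\{\rho/10,\ \eps/(2K)\}$, such that for all $0<\beta\le\bar\beta$,
\[
G_\beta(\gamma)<G_\beta(\gamma_\beta)+\theta^2/(3\kappa)\quad\Longrightarrow\quad D(\gamma_\beta,\gamma)\le\theta .
\]
\end{lemma}
\begin{proof}
Up to a constant, $\Gamma(z)=\E[(v(g)-v(0))R_z(g)]-\ln\det(I+B)$. Since $\|A\|\le1$ and $\|x\|^2\le3d$,
\[
|v(y)-v(0)|\le(\bar\beta K+\sqrt{3d})\|y\|+\tfrac12\|y\|^2 .
\]
By Lemma~\ref{lem:ratio} and Cauchy--Schwarz, the third derivative of $\Gamma$ along any unit direction is bounded on $\|z\|\le\rho$ by some $P=\poly$.

Take $\theta=\min\{\rho/10,\ \eps/(2K),\ 1/(P\kappa)\}$. For $\|z\|=\theta$, Taylor's theorem and Lemma~\ref{lem:curv} give
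\[
\Gamma(z)-\Gamma(0)\ge\frac{\theta^2}{2\kappa}-\frac{P\theta^3}6\ge\frac{\theta^2}{3\kappa}.
\]
By convexity, the same lower bound holds when $\|z\|>\theta$.
\end{proof}

\subsection{The Algorithm: Proof of Theorem~\ref{thm:engine}}

Set $\beta_1=\rho/(2K)$ and $\beta_{i+1}=\min\{\bar\beta,\ \beta_ie^{\rho/(10\sigma)}\}$. The sequence reaches $\beta_T=\bar\beta$ after $T=O(\sigma\Lambda)=O(\sqrt d\,\Lambda^{3/2})$ steps. Start with $\hat\gamma_0=\cN(0,I)$, and let $J=\poly$ be chosen below.

\begin{mdframed}
\textbf{Round $i$, for $i=1,\dots,T$.} Write $\hat\gamma_{i-1}=\cN(\hat x,\hat A\hat A^\top)$, and use coordinates there.
\begin{enumerate}
\item Draw independent standard Gaussians $g_1,\dots,g_J$. Query $F$ at $\hat x$ and at all the points $\hat x+\hat Ag_j$.
\item With no further queries, run $J$ steps of projected stochastic gradient descent on $\beta_i\Phi+\Psi$ over the ball $\|z\|\le\rho$. At step $j$ and current point $z$, use the gradient estimate
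\[
\beta_i\big(F(\hat x+\hat Ag_j)-F(\hat x)\big)\nabla_zR_z(g_j)+\nabla\Psi(z).
\]
\item Set $\hat\gamma_i=\hat\gamma_{i-1}[\bar z]$, where $\bar z$ is the average iterate.
\end{enumerate}
\textbf{Output} the mean of $\hat\gamma_T$.
\end{mdframed}

We show by induction that $D(\gamma_{\beta_i},\hat\gamma_i)\le\theta$, with failure probability at most $\eps/T$ in each round.

\emph{The target lies in the ball.} For $i=1$, Lemma~\ref{lem:speed} gives $D(\hat\gamma_0,\gamma_{\beta_1})\le\rho$. For $i>1$, the induction hypothesis and Lemmas~\ref{lem:tri} and~\ref{lem:speed} give
\[
1+D(\hat\gamma_{i-1},\gamma_{\beta_i})\le\frac{e^{\rho/10}}{1-\rho/10}\le1+\rho .
\]
So the minimum over the ball is the global minimum of $G_{\beta_i}$.

\emph{The descent finds it.} We have
\[
\Phi(z)=F(\hat x)+\E\big[(F(\hat x+\hat Ag)-F(\hat x))R_z(g)\big],
\]
and the $j$th iterate is independent of $g_j$. So the gradient estimates are unbiased. The induction hypothesis, \eqref{eq:iso} and Lemma~\ref{lem:opt} give $\|\hat A\|\le2$ and $\|\hat x\|\le\sqrt{3d}+1$. Hence $\nabla\Psi$ is polynomially bounded on the ball, and $|F(\hat x+\hat Ag)-F(\hat x)|\le2K\|g\|$. By Lemma~\ref{lem:ratio}, applied to each of the $O(d^2)$ coordinates of $z$, the estimates have second moment at most $Y^2$ for some $Y=\poly$.

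For a convex function on a ball of radius at most $1$, with such estimates and a suitable constant step size, the average iterate has expected suboptimality $O(Y/\sqrt J)$~\cite{NJLS}. By Markov's inequality, some $J=\poly$ makes the suboptimality smaller than $\theta^2/(3\kappa)$, except with probability $\eps/T$. Lemma~\ref{lem:growth} completes the induction.

Finally, the output is within distance $\theta$ of the mean of $\gamma_{\bar\beta}$, because $\|A\|\le1$. By Lemma~\ref{lem:opt}, its value is at most $F(x^*)+3d/(2\bar\beta)+K\theta\le F(x^*)+\eps$.\qed

\section{Parallel SFM Upper Bound: Proof of Theorem~\ref{thm:ub}}

For $x\in\R^N$, let $S_i$ be the set of the $i$ largest coordinates, with ties broken arbitrarily, and let $x_{(i)}$ be the $i$th largest value. The Lov\'asz extension of $f$ is
\[
\hat f(x)=f(\emptyset)+\sum_{i=1}^Nx_{(i)}\big(f(S_i)-f(S_{i-1})\big).
\]
It is convex when $f$ is submodular~\cite{Lov}. It is affine on the cells cut out by the hyperplanes $x_i=x_j$, and its partial derivatives are marginals of $f$. It can be evaluated in one round of $N+1$ queries. For $x\in[0,1]^N$, the value $\hat f(x)$ is a convex combination of $f(S_0),\dots,f(S_N)$, and $\hat f(\mathbf 1_S)=f(S)$.

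Assume $N\ge2$, and define
\[
F(x)=\hat f(x)+2M\sum_i\operatorname{dist}(x_i,[0,1]).
\]
Marginals of $f$ are at most $2M$ in absolute value. So $F(x)\ge\hat f(\bar x)$, where $\bar x$ is $x$ clipped to the cube. It follows that $\min F=\min f$, attained at an indicator vector, whose norm is at most $\sqrt N$.

The function $F$ is convex and $4M\sqrt N$-Lipschitz. It bends only on the $O(N^2)$ hyperplanes $x_i=x_j$, $x_i=0$ and $x_i=1$. Theorem~\ref{thm:engine} with $\eps=1/N$ gives a point $x$ with $\hat f(\bar x)<\min f+1$. One of the sets $S_i$ of $\bar x$ then has value less than $\min f+1$. By integrality it is a minimizer, and one more round finds it.\qed

\subsection{Approximate SFM: Proof of Theorem~\ref{thm:apx}}

\emph{Upper bound.} Let $\delta=\Delta/(12N)$ and $\tilde F(x)=\E\hat f(x+\xi)$, with $\xi$ uniform on $[-\delta,\delta]^N$. Since $|\partial_i\hat f|\le1$, we have $|\tilde F-\hat f|\le\Delta/12$, and $\partial_i\tilde F$ is $(1/\delta)$-Lipschitz in $x_i$.

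As in~\eqref{eq:dist}, the Hessian of $\hat f$ is a sum of the matrices $(e_i-e_j)(e_i-e_j)^\top$ times nonnegative measures. So $\nabla^2\tilde F$ is almost everywhere a graph Laplacian with diagonal entries at most $1/\delta$. Its operator norm is therefore at most $2/\delta$. Averaging $J$ samples of $\nabla\hat f(x+\xi)$ takes one round and gives an unbiased estimate of $\nabla\tilde F(x)$ with variance at most $N/J$.

We apply Lan's accelerated stochastic gradient method~\cite{Lan}. For a convex function with $\ell$-Lipschitz gradient on a convex set of diameter $R$, and unbiased estimates of variance $s^2$, it has expected error $O(\ell R^2/T^2+sR/\sqrt T)$ after $T$ steps. On the unit cube this is $O(N/(\delta T^2)+N/\sqrt J)$. It is at most $\Delta/6$ for suitable $T=O(N/\Delta)$ and $J=O(N^2)$.

The resulting point has expected error at most $\Delta/3$ for $\hat f$. By Markov's inequality, with probability $2/3$ the best of its sets $S_i$ has value at most $\min f+\Delta$.

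\emph{Lower bound.} For $\Delta$ near $N^{2/3}$ this is essentially the approximation bound of~\cite{CCK}. In general, take
\[
k=1,\qquad p=\lfloor N/(48\Delta)\rfloor,\qquad\lambda=\max\{32p\lceil\ln Q\rceil,\ \lceil3\Delta/p\rceil\}.
\]
Then $n\ge12\Delta$. Also $(r+1)n\le2pn\le\max\{256p^3\lceil\ln Q\rceil,\ 24p\Delta+8p^2\}\le N$, by the assumption on $\Delta$.

Each element occurs in at most two terms, so $f_r/2$ and $f_{r-1}/2$ have marginals in $[-1,1]$. By the proof of Lemma~\ref{lem:gap}, their minima are at most $\mu/2$ and at least $\mu/2+n/8$ respectively, and $n/8>\Delta$. The value of a $\Delta$-approximate minimizer thus identifies the input. By Lemma~\ref{lem:hide}, at least $p$ rounds are needed.\qed

\section{Matroid Intersection: Proof of Theorem~\ref{thm:mi}}

The unweighted problem is the case of unit weights, so consider integer weights $w\in[-W,W]^N$, with $W\ge1$ and $N\ge2$. Let $\mathsf{opt}(w)$ be the maximum weight of a common independent set.

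\paragraph{Computing the optimal value.}
For $i=1,2$, let $h_i(x)$ be the maximum $x$-weight of an independent set of the $i$th matroid. This function is convex and $\sqrt N$-Lipschitz. By the greedy algorithm, it is affine on the cells cut out by the hyperplanes $x_e=x_{e'}$ and $x_e=0$. It can be evaluated in one round, by asking for the ranks of the prefixes of the sorted order.

Edmonds~\cite{Edm} proved that the convex hull of the common independent sets is the intersection of the two independent-set polytopes. By linear programming duality this gives the weight-splitting formula (see~\cite[Chapter 41]{Sch})
\[
\mathsf{opt}(w)=\min_{x\in\R^N}\ h_1(x)+h_2(w-x).
\]
Each $h_i$ is monotone and treats negative coordinates as zero. So clipping $x_e$ to $[0,\max\{w_e,0\}]$ does not increase the objective, and some minimizer lies in $[0,W]^N$.

Thus $F(y)=h_1(Wy)+h_2(w-Wy)$ meets the hypotheses of Theorem~\ref{thm:engine}, with $d=N$, $m=O(N^2)$ and $K=2W\sqrt N$. Take $\eps=1/(4N^2)$, evaluate $F$ at the output and round down. This yields $\mathsf{opt}(w)$ with probability at least $1-\eps$, in $O(\sqrt N\log^{3/2}(NW))$ rounds.

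\paragraph{Finding an optimal set.}
We use the standard reduction from search to weighted decision (see~\cite{GGR}). Put $w'_e=(2N^3+1)w_e+\xi_e$, with the $\xi_e$ independent and uniform in $\{1,\dots,2N^2\}$. Every $w'$-optimal set is $w$-optimal. By the isolation lemma~\cite{MVV}, the $w'$-optimal set $I^*$ is unique with probability at least $1-1/(2N)$.

In that case, $e\in I^*$ exactly when lowering $w'_e$ by one lowers the optimum. We compute all $N+1$ of these optima in parallel. Their weights are bounded by $\poly(N)\,W$, and all the computations succeed with probability at least $1-(N+1)/(4N^2)\ge1-1/(2N)$.\qed

\section{Concluding Remarks}

For polynomial range, and for matroid intersection with rank oracles, the number of rounds is now between $\tilde\Omega(N^{1/3})$ and $\tilde O(N^{1/2})$. We expect the lower exponent to be correct, but we have not proved this. Theorem~\ref{thm:apx} confirms it only for bounded marginals and additive error about $N^{2/3}$. It also shows that a polynomially better lower bound with bounded marginals must come from instances with a polynomially smaller gap.

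Our algorithm uses $\poly(N,M)$ queries, because the optimal Gaussian can be affected by events of probability polynomially small in $M$. We do not know whether $\tilde O(\sqrt N\log M)$ rounds suffice with $\poly(N)$ queries for every range, or whether the dependence on $M$ in Theorem~\ref{thm:lb} is the right one.

\end{document}
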